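\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\onu}{\overline{\nu}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The almost-sure growth of the stochastic heat equation with multiplicative L\'evy noise, and the sharp condition for greedy lattice animals}
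\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the parabolic Anderson model on $\R^d$ driven by a L\'evy space-time white noise with positive jumps. At a fixed spatial point, $t^{-1}\log Y(t,x)$ converges almost surely, in continuous time, to a constant. We give a necessary and sufficient condition on the L\'evy measure for this constant to be finite, and an integral test for faster growth. The same method determines which nonnegative i.i.d.\ weights on $\Z^D$ give linear growth for greedy lattice animals, greedy paths and directed last passage percolation. They are exactly the weights in the Lorentz space $L^{D,2D/(D+1)}$, and the growth rate is comparable to the Lorentz norm. This closes the gap between the necessary condition of Cox, Gandolfi, Griffin and Kesten and the sufficient condition of Martin.
\end{abstract}

\section{Introduction}

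Let $\dot\La$ be a L\'evy space-time white noise, and let $Y$ solve the parabolic Anderson model
\begin{equation}\label{SHE}
\partial_tY(t,x)=\Delta Y(t,x)+Y(t,x)\dot\La(t,x),\quad (t,x)\in(0,\infty)\times\R^d,\qquad Y(0,\cdot)=1.
\end{equation}
We ask how fast $Y(t,x)$ grows, almost surely, when $x$ is fixed and $t\to\infty$.

The main phenomenon already occurs for compound Poisson noise. In this section we therefore take $\dot\La=\sum_i\zeta_i\delta_{(\tau_i,\eta_i)}$, where the $(\tau_i,\eta_i)$ form a Poisson process of unit intensity and the $\zeta_i\geq1$ are i.i.d. We write $\onu(u)=\p(\log\zeta_1>u)$. The solution is a sum over all finite chains of jumps,
\begin{equation}\label{eq:chains}
Y(t,x)=\sum_{N=0}^\infty\ \sum_{0<\tau_{i_1}<\dots<\tau_{i_N}<t}\ \prod_{j=1}^N\zeta_{i_j}\,g(\tau_{i_{j+1}}-\tau_{i_j},\eta_{i_{j+1}}-\eta_{i_j}).
\end{equation}
Here $g(t,x)=(4\pi t)^{-d/2}e^{-|x|^2/(4t)}$, the point with index $i_{N+1}$ is $(t,x)$, and the term $N=0$ equals $1$.

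\begin{theoremA}\label{thm:A}
There is a constant $\gamma\in[0,\infty]$ such that, for every $x\in\R^d$,
\[
\lim_{t\to\infty}\frac{\log Y(t,x)}{t}=\gamma\quad\text{a.s.}
\]
The constant $\gamma$ is finite if and only if
\begin{equation}\label{eq:test}
\int_1^\infty\big(u^{d+1}\onu(u)\big)^{\frac2{d+2}}\,\frac{\dd u}{u}<\infty.
\end{equation}
\end{theoremA}

The exponent in \eqref{eq:test} has a simple explanation. Suppose that the jumps with $\log\zeta\approx w$ have density $\rho$. A path can reach one of them per time $\ell$ by detours of size $r$, where $\rho\ell r^d\approx1$. The heat kernel charges $r^2/\ell$ for a detour, so this pays when $r^2/\ell\approx w$. The gain per unit time is then $w/\ell\approx(w^{d+1}\rho)^{2/(d+2)}$. Detours on different time scales are orthogonal, so the gains from dyadic values of $w$ add up. The main point of the proof is that no path does better.

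When \eqref{eq:test} barely fails, the same integral gives the order of growth. We write $a\asymp b$ if $a/b$ is eventually bounded between two positive constants.

\begin{theoremA}\label{thm:B}
Suppose that $\onu(u)\asymp u^{-d-1}(\log u)^{-\beta}$ with $\beta\in\R$. Then $\gamma<\infty$ if and only if $\beta>1+d/2$. Otherwise, almost surely,
\[
\log Y(t,x)\asymp\begin{cases}t\log\log t&\text{if }\beta=1+d/2,\\ t(\log t)^{1-2\beta/(d+2)}&\text{if }\beta<1+d/2.\end{cases}
\]
\end{theoremA}

Behind Theorem~\ref{thm:A} lies a classical optimization problem. Attach i.i.d.\ copies of a random variable $X\geq0$ to the sites of $\Z^D$, where $D\geq2$. Let $N_n$ be the largest total weight of a connected set of $n$ sites containing the origin (a \emph{greedy lattice animal}). Let $T_n$ be the largest total weight of a directed path from $0$ to $(n,\dots,n)$ (the \emph{last passage time}).

\begin{theoremA}\label{thm:C}
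The ratios $N_n/n$ and $T_n/n$ converge almost surely to constants in $[0,\infty]$. Each limit is finite if and only if
\[
\int_1^\infty\big(u^D\,\p(X>u)\big)^{\frac2{D+1}}\,\frac{\dd u}u<\infty.
\]
\end{theoremA}

We now relate these results to earlier work. Chong and Kevei \cite{CK20} showed that with additive L\'evy noise, short tall peaks destroy the strong law of large numbers for $Y(t,x)$. They left the pathwise behavior of \eqref{SHE} as an open problem. Since then, existence and moment intermittency for \eqref{SHE} have been established in \cite{BL22,BCL23}, extending \cite{CK19}, and the spatial peaks at a fixed time have been described in \cite{CK23}. Almost-sure exponents were known for a lattice equation \cite{CMS05} and for spatially smoothed Poisson noise \cite{CY05}. For bounded jumps, our proof of convergence along integer times follows the standard route for such models. Theorem~\ref{thm:A} adds continuous time, arbitrary large jumps and the exact criterion. In particular, the peaks at a fixed location never change the exponential rate.

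Cox, Gandolfi, Griffin and Kesten \cite{CGGK93} showed that $\E[X^D]<\infty$ is necessary for the linear growth of $N_n$. Together with \cite{GK94}, they showed that $\E[X^D(\log^+X)^{D+\eps}]<\infty$ is sufficient. Martin \cite{Mar02,Mar04} weakened the sufficient condition to $\int_0^\infty\p(X>u)^{1/D}\,\dd u<\infty$. Ganguly, Ginsburg and Nam \cite{GGN24} proved that the moment condition $\E[X^D]<\infty$ is not sufficient. For $D=2$ and $\p(X>u)\asymp u^{-2}$, they bounded $T_n$ between the orders $n(\log n)^{3/4}/\log\log n$ and $n\log n$. To our knowledge, no necessary and sufficient condition was known in any dimension. For tails $u^{-D}(\log u)^{-\beta}$, the moment condition reads $\beta>1$, Martin's condition reads $\beta>D$, and Theorem~\ref{thm:C} places the threshold at $\beta=(D+1)/2$.

Our lower bound adds detours from coarse to fine scales. This idea is used for last passage percolation in \cite{GGN24}, and it is familiar from matching problems \cite{LS89} and from the related variational problems in \cite{DW23,OPW25}. We adapt it to arbitrary tails. The new ingredient is the upper bound. We split the kinetic energy of a path into frequency bands and charge each size of weight to its own band. Each band is then handled by a first moment computation. For the unsplit energy, such computations appear in \cite{BT19}. The use of ellipsoids to improve on a scale-by-scale sum is in the spirit of Talagrand's treatment of matchings \cite{Tal14}.

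Section~\ref{sect:results} states the general results, which contain Theorems~\ref{thm:A} and~\ref{thm:C}. Section~\ref{sect:proofs} gives the proofs. Large jumps are treated in Section~\ref{sect:large} and bounded jumps in Section~\ref{sect:bounded}, and the two are combined in Section~\ref{sect:main}.

Unless stated otherwise, $c$ and $C$ are positive finite constants that depend only on the dimension. Their values may differ between occurrences.

\section{Results}\label{sect:results}

From now on,
\[
\La(\dd t,\dd x)=m_0\,\dd t\,\dd x+\sum_i\zeta_i\delta_{(\tau_i,\eta_i)}(\dd t,\dd x),
\]
where $m_0\in\R$ and the $(\tau_i,\eta_i,\zeta_i)$ form a Poisson process with intensity $\dd t\,\dd x\,\la(\dd z)$. We assume that $\la$ is a L\'evy measure on $(0,\infty)$ with
\begin{equation}\label{eq:small}
\int_{(0,1)}z|\log z|\,\la(\dd z)<\infty.
\end{equation}
This is the condition on the small jumps used in \cite{CK20}. We assume nothing about the large jumps.

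We define $Y(t,x)\in(0,\infty]$ as $e^{m_0t}$ times the right-hand side of \eqref{eq:chains}. It is finite precisely when $\int_1^\infty(\log z)^{d/2}\la(\dd z)<\infty$, and it is then a mild solution to \eqref{SHE}; see \cite{BL22,BCL23}. Our proofs use only the series itself.

\subsection{Multiplicative noise}

Let $\nu$ be the image of $\la|_{(1,\infty)}$ under $z\mapsto\log z$. It is a finite measure on $(0,\infty)$ with tail $\onu(u)=\la((e^u,\infty))$. Put
\begin{equation}\label{eq:J}
J(U)=\int_0^U\big(u^{d+1}\onu(u)\big)^{\frac2{d+2}}\,\frac{\dd u}u,\qquad J=J(\infty).
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:small}. There is a constant $\gamma\in[m_0,\infty]$ such that, for every $x\in\R^d$, almost surely $t^{-1}\log Y(t,x)\to\gamma$ as $t\to\infty$. Moreover,
\begin{equation}\label{eq:gamma}
cJ-C\leq\gamma-m_0\leq CJ+2^{d/2}\int(z\wedge1)\,\la(\dd z).
\end{equation}
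In particular, $\gamma<\infty$ if and only if $J<\infty$.
\end{theorem}

\begin{corollary}
If $\la\neq0$ and the mean $m=m_0+\int z\,\la(\dd z)$ is finite, then $\gamma<m$. Hence, for centered noise in any dimension, $Y(t,x)$ tends to $0$ exponentially fast, almost surely.
\end{corollary}

\begin{proof}
The strong intermittency theorem of \cite{BCL23} states that, under these assumptions, $\lim_{t\to\infty}t^{-1}\log\E[Y(t,x)^p]<pm$ for $0<p<1$. (It is formulated for the point-to-line partition function, which has the law of $Y(t,x)$ by time reversal.) Now apply Markov's inequality and Theorem~\ref{thm:main}.
\end{proof}

For normalizations that grow faster than $t$, we have the following test. Write $\Phi(U)=\int_{(U,\infty)}u^{d/2}\,\nu(\dd u)$ and, for $f\colon[1,\infty)\to(0,\infty)$,
\[
I(f)=\int_1^\infty t^{d/2}\,\Phi(f(t))\,\dd t,\qquad \kappa(f)=\limsup_{t\to\infty}\frac{tJ(f(t))}{f(t)}.
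\]

\begin{theorem}\label{thm:test}
Assume \eqref{eq:small}, and suppose that $f(t)/t$ is nondecreasing and tends to infinity. Fix $x\in\R^d$.
\begin{enumerate}
\item If $I(f)=\infty$, then $\limsup_{t\to\infty}\log Y(t,x)/f(t)=\infty$ almost surely.
\item If $I(f)<\infty$, then almost surely
\[
c\,\kappa(f)\leq\limsup_{t\to\infty}\frac{\log Y(t,x)}{f(t)}\leq C\kappa(f).
\]
\end{enumerate}
\end{theorem}

The integral $I(f)$ detects single exceptional jumps. The quantity $\kappa(f)$ measures the combined effect of all scales.

\begin{example}
Let $\onu(u)\asymp u^{-\alpha}$ with $d/2<\alpha<d+1$. Then $I(f)$ is finite if and only if $\int_1^\infty t^{d/2}f(t)^{d/2-\alpha}\,\dd t$ is. In that case $t^{1+d/2}f(t)^{d/2-\alpha}\to0$, which gives $\kappa(f)=0$. So the limit superior of $\log Y(t,x)/f(t)$ is $0$ or $\infty$, depending on whether this integral converges or diverges.
\end{example}

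\begin{remark}
If the jumps have both signs, then $|Y|$ is at most the solution with jumps $|\zeta_i|$, so the upper bounds remain valid. The lower bounds use positivity, and we make no claim about them in the signed case.
\end{remark}

\subsection{Greedy lattice animals and last passage percolation}

Let $D\geq2$, and let $(X_y)_{y\in\Z^D}$ be i.i.d.\ copies of $X\geq0$. Besides $N_n$ and $T_n$, consider the largest weight $M_n$ of a self-avoiding path with $n$ sites that starts at $0$. Clearly $T_n\leq M_{Dn+1}$ and $M_n\leq N_n$. Define the Lorentz quasi-norm
\[
\|X\|=\bigg(\int_0^\infty\big(u\,\p(X>u)^{1/D}\big)^q\,\frac{\dd u}u\bigg)^{1/q},\qquad q=\frac{2D}{D+1}.
\]
The choice $q=1$ would give Martin's condition, and $q=D$ the moment condition.

\begin{theorem}\label{thm:lattice}
Let $X\geq0$ have an arbitrary law.
\begin{enumerate}
\item Each of $T_n/n$, $M_n/n$ and $N_n/n$ converges almost surely to a constant in $[c\|X\|,C\|X\|]$. The constants are infinite if $\|X\|=\infty$.
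\item For every $n\geq1$, we have $cK_n\leq\E[T_n]\leq\E[N_{Dn+1}]\leq CK_n$, where
\[
K_n=\inf_{U\geq0}\Big\{n\|X\wedge U\|+n^D\,\E[(X-U)_+]\Big\}.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}
If $\p(X>u)\asymp u^{-D}$, then $\E[T_n]\asymp\E[N_n]\asymp n(\log n)^{(D+1)/(2D)}$. In the plane, the order is $n(\log n)^{3/4}$.
\end{corollary}

\begin{proof}
The choice $U=n$ gives $K_n=O(n(\log n)^{1/q})$. If $U\geq\sqrt n$, the first term in $K_n$ is at least of this order. If $U\leq\sqrt n$, the second term is at least of order $n^{3/2}$.
\end{proof}

\section{Proofs}\label{sect:proofs}

The drift only multiplies $Y$ by $e^{m_0t}$, and the noise is translation invariant. So we take $m_0=0$ and study $Y_0(t)=Y(t,0)$.

In the lattice problem we put $d=D-1$ and let $\nu$ be the law of $X$ restricted to $(0,\infty)$. Then $q=2(d+1)/(d+2)\in(1,2)$ and $J=\|X\|^q$. This allows us to treat both problems together.

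\subsection{Some technical lemmas and notation}

A weight $u$ has \emph{level} $k\in\Z$ if $w_k<u\leq2w_k$, where $w_k=2^k$. Set
\[
\rho_k=\nu((w_k,2w_k]),\qquad J_k=(w_k^{d+1}\rho_k)^{\frac2{d+2}}.
\]

\begin{lemma}\label{lem:levels}
We have
\[
\sum_{k:\,w_k\leq U}J_k\leq CJ(U),\qquad J\leq C\sum_kJ_k,\qquad \int u^{d+1}\,\nu(\dd u)\leq CJ^{1+d/2}.
\]
\end{lemma}

\begin{proof}
The first bound holds because $\rho_k\leq\onu(u)$ for $u\in[w_k/2,w_k]$. For $u\geq w_k$, we have $\onu(u)^{2/(d+2)}\leq\sum_{j\geq k}\rho_j^{2/(d+2)}$. Hence $J\leq C\sum_k\sum_{j\geq k}2^{-q(j-k)}J_j$, which gives the second bound. The last integral is at most $C\sum_kJ_k^{1+d/2}$, so the third bound follows from the first.
\end{proof}

Our error probabilities will be expressed through
\[
\Psi(t,U)=t^{1+d/2}\int u^{d/2}\Big(1\wedge\frac uU\Big)^{d+2}\,\nu(\dd u).
\]

\begin{lemma}\label{lem:sum}
If $f(t)/t$ is nondecreasing and $I(f)<\infty$, then for every $\eps\in(0,1]$,
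\[
\sum_{n\geq0}\Psi(2^{n+1},\eps f(2^n))<\infty.
\]
If $J<\infty$, this applies to $f(t)=t$.
\end{lemma}

\begin{proof}
Let $s(u)=\inf\{t\geq1:f(t)\geq u\}$. For $t>s(u)$, we have $f(t)\geq ut/s(u)$. Therefore
\[
\sum_{n\geq0}2^{n(1+d/2)}\Big(1\wedge\frac u{\eps f(2^n)}\Big)^{d+2}\leq C\eps^{-d-2}s(u)^{1+d/2}.
\]
By Fubini's theorem, $I(f)=\int u^{d/2}\int_1^{s(u)}t^{d/2}\,\dd t\,\nu(\dd u)$. Since $\nu$ is finite, $I(f)<\infty$ also implies $\int u^{d/2}\nu(\dd u)<\infty$. Thus $\int u^{d/2}s(u)^{1+d/2}\nu(\dd u)<\infty$, and the first claim follows. The second follows from the last bound of Lemma~\ref{lem:levels}.
\end{proof}

A \emph{path} is an absolutely continuous function $\phi\colon[0,\infty)\to\R^{d'}$ with $\phi(0)=0$ and finite energy $\En(\phi)=\int_0^\infty|\dot\phi|^2$. Here $d'$ is $d$ or $d+1$. Let $(h_I)$ be the Haar basis of $L^2(0,\infty)$, indexed by the dyadic intervals $I$ of all lengths. With $\phi_I=\int\dot\phi\,h_I$, we have $\En(\phi)=\sum_I|\phi_I|^2$.

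For $\ell>0$, define the \emph{energy at scale $\ell$} by
\[
\En_\ell(\phi)=\sum_I\omega_\ell(|I|)\,|\phi_I|^2,\qquad \omega_\ell(s)=\Big(\frac s\ell\wedge\frac\ell s\Big)^{1/2}.
\]
Clearly $\En_\ell\leq\En$. Moreover, since $2\sum_{i\geq0}2^{-i/4}<13$,
\begin{equation}\label{eq:split}
\sum_k\En_{\ell_k}(\phi)\leq13\,\En(\phi)\qquad\text{whenever }\ell_{k+1}\geq\sqrt2\,\ell_k\text{ for all }k.
\end{equation}

Although $\En_\ell$ is much smaller than $\En$, it still confines the values of a path. Let $v_\ell(s)=s/\omega_\ell(s)$, with $v_\ell(0)=0$. Note that $v_\ell(s)=\ell v_1(s/\ell)$.

\begin{lemma}\label{lem:volume}
Let $0=s_0\leq s_1\leq\dots\leq s_N$, $a>0$ and $\delta\geq0$. Consider all $(y_1,\dots,y_N)\in(\R^{d'})^N$ for which some path satisfies $\En_\ell(\phi)\leq aN$ and $|\phi(s_i)-y_i|\leq\delta$ for every $i$. They lie in an ellipsoid of volume at most
\[
C^N\prod_{i=1}^N\big(a\,v_\ell(s_i-s_{i-1})+\delta^2\big)^{d'/2}.
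\]
\end{lemma}

\begin{proof}
Write $\phi_I=(a/\omega_\ell(|I|))^{1/2}\xi_I$ and $y_i=\phi(s_i)+\delta e_i$, with $y_0=e_0=0$. We may take $\sum_I|\xi_I|^2+\sum_i|e_i|^2\leq2N$. By Parseval's identity,
\[
y_i-y_{i-1}=\sum_I\Big(\frac a{\omega_\ell(|I|)}\Big)^{1/2}\xi_I\int_{s_{i-1}}^{s_i}h_I+\delta(e_i-e_{i-1}).
\]
So the vector of increments lies in the image of a Hilbert ball of radius $\sqrt{2N}$ under a linear map $L$ into $\R^{Nd'}$.

We bound the rows of $L$. Suppose that $s=s_i-s_{i-1}>0$, and let $r$ be a power of $2$. Among the intervals of length $r$, at most two have $\int_{s_{i-1}}^{s_i}h_I\neq0$. For these, the square of the integral is at most $(r\wedge s)^2/r=s(\frac rs\wedge\frac sr)$. In addition, $\omega_\ell(r)\geq\omega_\ell(s)(\frac rs\wedge\frac sr)^{1/2}$. Summing over $r$, we find that each of the $d'$ rows belonging to $i$ has squared norm at most $Cav_\ell(s)+2\delta^2$. This bound also holds if $s=0$.

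The image ellipsoid has volume $\det(LL^*)^{1/2}$ times the volume of a ball of radius $\sqrt{2N}$ in $\R^{Nd'}$. The latter volume is at most $C^N$. By Hadamard's inequality, $\det(LL^*)$ is at most the product of the squared norms of the rows. Finally, passing from increments to positions preserves volume.
\end{proof}

We apply this lemma in two settings, each with a time horizon $t>0$.
\begin{itemize}
\item[(P)] The \emph{points} form a Poisson process on $[0,t]\times\R^d$ with intensity $\rho$. Paths take values in $\R^d$, and $\phi$ \emph{visits} $(s,y)$ if $\phi(s)=y$.
\item[(L)] Each site of $\Z^{d+1}$ is a \emph{point} with probability $\rho$, independently. Paths take values in $\R^{d+1}$ and are required to be $1$-Lipschitz. A path $\phi$ \emph{visits} $y$ if $\phi(s)=y$ for some $s\leq t$.
\end{itemize}

\begin{lemma}\label{lem:first}
Let $a,\ell>0$, and in setting (L) assume that $1\leq a\leq\ell$. Let $A_N$ be the event that some path with $\En_\ell(\phi)\leq aN$ visits at least $N$ distinct points. There is $C_1=C_1(d)$ such that
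\begin{equation}\label{eq:first}
\p(A_N)\leq e^{t/\ell}x^N,\qquad\text{where } x=C_1\rho\,a^{d/2}\ell^{1+d/2}.
\end{equation}
If $x\leq e^{-3}$, there is a random integer $R\geq0$ with $\E[R]\leq Cxe^{-t/\ell}$ such that every path visits at most $t/\ell+R+\En_\ell(\phi)/a$ points.
\end{lemma}

\begin{proof}
In setting (P), we take the expected number of time-ordered $N$-tuples of points in the ellipsoid of Lemma~\ref{lem:volume} with $\delta=0$. Since $1\leq e^{t/\ell}\prod_ie^{-(s_i-s_{i-1})/\ell}$ for $s_N\leq t$, this gives
\[
\p(A_N)\leq e^{t/\ell}\Big(C\rho\int_0^\infty(av_\ell(s))^{d/2}e^{-s/\ell}\,\dd s\Big)^N.
\]
The integral equals $Ca^{d/2}\ell^{1+d/2}$.

In setting (L), let $\delta=\sqrt{a\ell}\in[1,\ell]$. Order $N$ visited points by their first visiting times, and round these times down to multiples $s_i$ of $\delta$. The unit cube centered at the $i$th point lies within distance $C\delta$ of $\phi(s_i)$. For given $s_1,\dots,s_N$, Lemma~\ref{lem:volume} therefore bounds the number of possible tuples of sites by
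\[
C^N\prod_{i=1}^N\delta^{d+1}\big(v_1((s_i-s_{i-1})/\ell)+1\big)^{(d+1)/2}.
\]
A given tuple of distinct sites consists of points with probability $\rho^N$. Summing over the $s_i$, we get
\[
\p(A_N)\leq e^{t/\ell}\Big(C\rho\,\delta^{d+1}\sum_{j\geq0}\big(v_1(j\delta/\ell)+1\big)^{(d+1)/2}e^{-j\delta/\ell}\Big)^N\leq e^{t/\ell}(C\rho\,\delta^d\ell)^N.
\]
This proves \eqref{eq:first}, because $\delta^d\ell=a^{d/2}\ell^{1+d/2}$.

For the last claim, put $R=\sum_{N>t/\ell}N\one_{A_N}$. If a path visits $N$ points, where $N>t/\ell$ and $N\geq\En_\ell(\phi)/a$, then $A_N$ occurs and $N\leq R$. Furthermore,
\[
\E[R]\leq\sum_{N>t/\ell}Ne^N\,x\,e^{-3(N-1)}\leq Cxe^{-t/\ell}.\qedhere
\]
\end{proof}

\subsection{Large jumps}\label{sect:large}

We now give the points weights. In setting (P), the weighted points form a Poisson process with intensity $\dd s\,\dd y\,\nu(\dd u)$. In setting (L), the site $y$ has weight $X_y$. In both cases, the points of level $k$ are as above with $\rho=\rho_k$. Put $A=416$.

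\begin{proposition}\label{prop:bulk}
Let $t,U>0$. In setting (P), consider the levels with $w_k\leq U$. In setting (L), consider the levels with $1\leq w_k\leq U$, and assume that $U\leq t/(2A)$ and $J\leq\eps_0$, where $\eps_0=\eps_0(d)>0$ is small enough. There is a random variable $R\geq0$ with
\[
\E[R]\leq CU,\qquad \p(R>0)\leq C\Psi(t,U),
\]
such that, for every path $\phi$, the visited points of these levels have total weight at most
\[
\tfrac1{16}\En(\phi)+C(U+tJ(U))+R.
\]
\end{proposition}

\begin{proof}
For the levels under consideration, define
\[
b_k=\frac Ut\Big(\frac{w_k}U\Big)^{1/2}+C_2\sum_{j:\,w_j\leq U}2^{-|j-k|/2}J_j,\qquad \ell_k=\frac{w_k}{b_k},\qquad a_k=Aw_k.
\]
We have $b_{k+1}\leq\sqrt2\,b_k$, so $\ell_{k+1}\geq\sqrt2\,\ell_k$. By Lemma~\ref{lem:levels}, $t\sum_kb_k\leq C(U+tJ(U))$. Also $t/\ell_k\geq(U/w_k)^{1/2}\geq1$.

We apply Lemma~\ref{lem:first} to the points of level $k$, with $a=a_k$ and $\ell=\ell_k$. The corresponding value of $x$ is
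\[
x_k=C_1A^{d/2}\rho_kw_k^{d/2}\ell_k^{1+d/2}=C_1A^{d/2}(J_k/b_k)^{1+d/2}.
\]
Fix $C_2=C_2(d)$ so large that $x_k\leq e^{-3}$. In setting (L), we have $b_k\leq U/t+CJ\leq1/A$ if $\eps_0$ is small, so that $1\leq a_k\leq\ell_k$. The lemma provides integers $R_k$ with $\E[R_k]\leq C$ and
\[
\p(R_k>0)\leq\E[R_k]\leq C\rho_kw_k^{d/2}t^{1+d/2}e^{-(U/w_k)^{1/2}}.
\]
Thus $R=2\sum_kw_kR_k$ has the stated properties. By \eqref{eq:split}, the total weight visited by $\phi$ is at most
\[
\sum_k2w_k\Big(\frac t{\ell_k}+R_k+\frac{\En_{\ell_k}(\phi)}{Aw_k}\Big)\leq2t\sum_kb_k+R+\frac{26}A\En(\phi).\qedhere
\]
\end{proof}

We return to the noise. Give the jump $(\tau_i,\eta_i,\zeta_i)$ the weight $u_i=\log^+\zeta_i$, and for $\theta>0$ define
\[
S_\theta(t)=\sup_\phi\Big\{\sum_{i:\ \tau_i<t,\ \eta_i=\ph i(t-\tau_i)}u_i-\theta\,\En(\phi)\Big\}.
\]
The paths start at $(t,0)$ and run backward in time. For fixed $t$, the jumps with $u_i>0$ are thus as in setting (P). The function $S_\theta$ is nondecreasing, because a path can first wait at the origin.

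\begin{proposition}\label{prop:upper}
For all $t,U>0$,
\[
\p\Big(S_{1/8}(t)>C\big(U+tJ(U)\big)\Big)\leq C\Psi(t,U).
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:bulk}, it suffices to bound the probability of the following event $B$: some path $\phi$ collects weight more than $\En(\phi)/16$ from the levels with $w_k>U$.

On $B$, choose finitely many of these points whose weight already exceeds $\En(\phi)/16$. Let $n_k$ of them have level $k$, and put $M=\max_kw_kn_k^2$. Every level that occurs has $w_k\leq M$. The chosen weight is therefore at most
\[
2\sum_kw_kn_k\leq2\sum_{k:\,w_k\leq M}\sqrt{w_kM}\leq7M.
\]
Hence, for some $k$ with $w_k>U$ and some $N\geq1$, the path visits $N$ points of level $k$ and satisfies $\En(\phi)\leq112\,w_kN^2$.

By \eqref{eq:first} with $\ell=t/N$ and $a=112\,w_kN$, this has probability at most $y_k^N$, where $y_k=C\rho_kw_k^{d/2}t^{1+d/2}$. If $\sum_{w_k>U}y_k\leq1/2$, then $\p(B)\leq2\sum_{w_k>U}y_k$. Otherwise this inequality is trivial. Its right-hand side is at most $C\Psi(t,U)$.
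\end{proof}

The next proposition is the matching lower bound. Its second part is needed only for the lattice.

\begin{proposition}\label{prop:lower}
In setting (P), suppose that $\nu$ is concentrated on $(0,U]$.
\begin{enumerate}
\item There are a random path $\phi$, vanishing on $[t,\infty)$, and a finite set of points visited by $\phi$, of total weight $W$, such that $W-\frac14\En(\phi)\geq B$. Here $B$ is a sum of independent random variables with values in $[0,U]$, and
\[
\E[B]\geq c\,tJ-CU.
\]
\item Let $\sigma>0$, and suppose that $J\leq c\sigma^2$ and that $\nu$ has mass at most $1$. Then $\phi$ can be taken $\sigma$-Lipschitz. Moreover, the times of the chosen points differ from each other, and from $0$ and $t$, by at least $cJ^{1/q-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Choice of scales.} For each level with $\rho_k>0$, let $\ell_k$ be the smallest number of the form $2^j$, $j\in\Z$, with $\ell_k\geq C_3w_k/J_k$. Choose $r_k$ so that the product of an interval of length $\ell_k/3$ and a ball of radius $r_k$ has volume $1/\rho_k$. Then $r_k^2/\ell_k=Cw_k(w_k/(J_k\ell_k))^{1+2/d}$. We can therefore fix $C_3=C_3(d)$ such that
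\begin{equation}\label{eq:tent}
6r_k^2/\ell_k\leq2w_k.
\end{equation}

Discard the levels with $\ell_k>t$. They satisfy $tJ_k\leq Cw_k$, so they contribute at most $CU$ to $t\sum_kJ_k$. Only finitely many levels remain, since $J_k\leq w_k^q\,\onu(0)^{2/(d+2)}$ and $q>1$.

Among levels with the same value of $\ell_k$, keep only the highest. It carries at least a quarter of their sum of $J_k$. Then sort the remaining levels by $\log_2\ell_k$ modulo $4$, and keep the class with the largest sum of $J_k$. The scales of the resulting set $\mathcal K$ differ by factors of at least $16$, and Lemma~\ref{lem:levels} gives
\begin{equation}\label{eq:kept}
t\sum_{k\in\mathcal K}J_k\geq c\,tJ-CU.
\end{equation}

\emph{Construction.} Start with $\phi=0$, and treat the levels of $\mathcal K$ in order of decreasing $\ell_k$. At level $k$, call an interval $[j\ell_k,(j+1)\ell_k]\subseteq[0,t]$ \emph{free} if its interior does not contain the time of a previously chosen point.

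There are at least $t/(2\ell_k)$ intervals. Each earlier level $j$ will have chosen at most $t/\ell_j$ points, so at most $t/(15\ell_k)$ intervals are not free. We use the first $\lceil t/(4\ell_k)\rceil$ free intervals.

In each of them, look for a point $(s,y)$ of level $k$ such that $s$ lies in the middle third of the interval and $|y-\phi(s)|\leq r_k$. If there is one, choose the earliest. Then add to $\phi$ the piecewise linear tent that vanishes outside the interval and equals $y-\phi(s)$ at time $s$.

All earlier breakpoints of $\phi$ are times of chosen points or multiples of $\ell_k$. So $\phi$ is linear on a free interval, and its derivative is orthogonal to that of the tent. The energy therefore increases by the energy of the tent, which is at most $6r_k^2/\ell_k$. The points chosen earlier remain on the path. By \eqref{eq:tent}, each successful search increases $W-\frac14\En(\phi)$ by at least $w_k/2$.

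Let $B$ be the sum of the amounts $w_k/2$ over all successful searches. Different levels are independent, and at a given level the search regions are disjoint and have volume $1/\rho_k$. Hence the searches succeed independently, each with probability $1-e^{-1}$. It follows that $\E[B]\geq ct\sum_{k\in\mathcal K}w_k/\ell_k\geq ct\sum_{k\in\mathcal K}J_k$. Together with \eqref{eq:kept}, this proves (1).

\emph{Slopes and separation.} For (2), we also skip the free intervals on which the current slope exceeds $\sigma/2$. At every stage,
\[
\En(\phi)\leq\sum_{k\in\mathcal K}\frac t{\ell_k}\,2w_k\leq CtJ.
\]
So at most $CtJ/(\sigma^2\ell_k)$ intervals are skipped at level $k$. This is at most $t/(8\ell_k)$ if $J\leq c\sigma^2$. Since $\frac12-\frac1{15}-\frac18>\frac14$, enough intervals remain, and the proof of (1) is unchanged.

A tent has slope at most $3r_k/\ell_k\leq CJ^{1/2}\leq\sigma/2$. Hence $\phi$ is $\sigma$-Lipschitz at every stage. A point chosen at level $k$ is at time distance at least $\ell_k/3$ from $0$, from $t$ and from all points chosen before it. Finally, $\rho_k\leq1$ implies $w_k\geq J_k^{1/q}$, so $\ell_k\geq cJ_k^{1/q-1}\geq cJ^{1/q-1}$.
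\end{proof}

For general $\nu$, we apply part (1) to the truncated weights $u\wedge U$, for which the integral $J$ becomes $J(U)$. Chernoff's bound $\p(B\leq\E[B]/2)\leq e^{-\E[B]/(8U)}$ then yields
\begin{equation}\label{eq:lowertail}
\p\big(S_{1/4}(t)<c\,tJ(U)\big)\leq e^{-c\,tJ(U)/U}\qquad\text{whenever }tJ(U)\geq CU.
\end{equation}

\subsection{Bounded jumps}\label{sect:bounded}

In this subsection, constants may depend on $\la$.

\begin{proposition}\label{prop:bounded}
Suppose that $\la$ has bounded support and satisfies \eqref{eq:small}, and let $m=\int z\,\la(\dd z)$. Then $\gamma=\lim_{n\to\infty}n^{-1}\E[\log Y_0(n)]$ exists and lies in $[0,m]$. Almost surely, $t^{-1}\log Y_0(t)\to\gamma$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Let $Z(s,y;t,x)$ be the analogue of \eqref{eq:chains} for the initial condition $\delta_y$ at time $s$. Then $Z(s,y;t,x)\geq g(t-s,x-y)$, and its mean is $e^{m(t-s)}g(t-s,x-y)$. Almost surely, for all integers $n<t$,
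\begin{equation}\label{eq:flow}
Y(t,x)=\int Y(n,y)Z(n,y;t,x)\,\dd y.
\end{equation}
Let $\mathcal F_n$ be generated by the jumps up to time $n$.

\emph{Integer times.} Put $F_n=\E[\log Y_0(n)]\in[0,mn]$. The measure $Z(n,y;n+k,0)\,\dd y$ is independent of $\mathcal F_n$, and its total mass has the law of $Y_0(k)$. Jensen's inequality in \eqref{eq:flow} gives $F_{n+k}\geq F_n+F_k$. Hence $F_n/n\to\gamma=\sup_nF_n/n$.

Let $Y^{(j)}$ be obtained from $Y_0(n)$ by deleting the jumps in the time interval $(j-1,j]$. Then $\Delta_j=\log(Y_0(n)/Y^{(j)})\geq0$. Given all other jumps, $e^{\Delta_j}$ has conditional mean $e^m$. The martingale differences of $\log Y_0(n)$ are
\[
D_j=\E[\Delta_j\mid\mathcal F_j]-\E[\Delta_j\mid\mathcal F_{j-1}],
\]
so $\E[e^{|D_j|}\mid\mathcal F_{j-1}]\leq e^{2m}$. As in \cite{LW09}, the inequality $e^{ps}\leq1+ps+p^2e^{|s|}$ for $|p|\leq1$ now gives
\begin{equation}\label{eq:conc}
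\E[Y_0(n)^p]\leq e^{pF_n+Cp^2n},\qquad|p|\leq1.
\end{equation}

\emph{Lower bound.} Let $Q$ be the unit cube centered at $0$, and put $V_n=\int_QY(n,y)\,\dd y$. By \eqref{eq:flow}, $Y_0(t)\geq cV_{n-1}$ for $t\in[n,n+1]$. By Jensen's inequality and \eqref{eq:conc}, $\E[V_n^{-p}]\leq e^{-pF_n+Cp^2n}$ for $0<p\leq1$. Markov's inequality and the Borel--Cantelli lemma give $\liminf_nn^{-1}\log V_n\geq\gamma-Cp$. Letting $p\downarrow0$, we obtain $\liminf_tt^{-1}\log Y_0(t)\geq\gamma$.

\emph{Upper bound.} Put $H_n=\int e^{-|y|}Y(n,y)\,\dd y$. By \eqref{eq:flow},
\[
H_n\leq C\sum_{i\in\Z^d}e^{-|i|}Y(n+1,i).
\]
For $0<p\leq1$, subadditivity of $s\mapsto s^p$ and \eqref{eq:conc} give $\E[H_n^p]\leq C_pe^{(p\gamma+Cp^2)n}$. As before, it follows that
\begin{equation}\label{eq:H}
\limsup_{n\to\infty}n^{-1}\log H_n\leq\gamma\quad\text{a.s.}
\end{equation}

It remains to control the peaks between integer times. Let $G(y)=|y|^{-d}e^{-|y|^2/16}$, so that $g(s,y)\leq CG(y)$ for $0<s\leq2$. Splitting each chain at its last jump, we get
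\begin{equation}\label{eq:peaks}
\sup_{t\in[n,n+1]}Y_0(t)\leq CH_{n-1}+C\sum_{n-1<\tau_i\leq n+1}\zeta_iG(\eta_i)Y(\tau_i,\eta_i).
\end{equation}
The expected number of jumps in this sum with $\zeta_iG(\eta_i)>n^2$ is at most $Cm/n^2$. So almost surely there are none for large $n$.

Let $\Sigma_n$ be the sum over the other jumps. For $s\in[n-1,n+1]$, we have $\E[Y(s,y)\mid\mathcal F_{n-2}]\leq Ce^{|y|}H_{n-2}$. Since $Y(\tau_i,\eta_i)$ depends only on earlier jumps, the compensation formula and \eqref{eq:small} give
\begin{align*}
\E[\Sigma_n\mid\mathcal F_{n-2}]&\leq CH_{n-2}\iint zG(y)e^{|y|}\one_{\{zG(y)\leq n^2\}}\,\dd y\,\la(\dd z)\\
&\leq CH_{n-2}\int z\big(1+\log^+(n^2/z)\big)\,\la(\dd z)\leq CH_{n-2}\log n.
\end{align*}
Thus $\p(\Sigma_n>n^2H_{n-2})\leq Cn^{-2}\log n$, which is summable. Now \eqref{eq:H} and \eqref{eq:peaks} imply $\limsup_tt^{-1}\log Y_0(t)\leq\gamma$.
\end{proof}

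\subsection{Proof of the main results}\label{sect:main}

We first compare $Y_0$ with the variational problem. Let $\widetilde Y$ be the solution built from the jumps $(\tau_i,\eta_i/\sqrt2,\zeta_i\wedge1)$. These form a Poisson process whose L\'evy measure has bounded support, satisfies \eqref{eq:small} and has first moment $\widetilde m=2^{d/2}\int(z\wedge1)\,\la(\dd z)$.

\begin{lemma}\label{lem:compare}
Almost surely, for all $t>0$,
\[
S_{1/4}(t)-2\pi d\,t\leq\log Y_0(t)\leq S_{1/8}(t)+\log\widetilde Y_0(t).
\]
Moreover, $\limsup_{t\to\infty}t^{-1}\log\widetilde Y_0(t)\leq\widetilde m$ almost surely.
\end{lemma}

\begin{proof}
Consider a chain in \eqref{eq:chains} with time increments $s_j$. Let $\phi$ be the path that interpolates it linearly, backward from $(t,0)$, and is constant afterwards. This path has the least energy among all paths visiting the chain. The term of the chain equals
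\[
e^{\sum_ju_{i_j}-\En(\phi)/4}\prod_j(\zeta_{i_j}\wedge1)(4\pi s_j)^{-d/2}.
\]
For the lower bound, keep a single chain of jumps with $\zeta_i>1$, and use $\sum_j\log(4\pi s_j)\leq4\pi t$. For the upper bound, use $\sum_ju_{i_j}\leq S_{1/8}(t)+\En(\phi)/8$. After the factor $e^{S_{1/8}(t)}$ is removed, what remains is the term of the same chain in $\widetilde Y_0(t)$. The last claim follows from Proposition~\ref{prop:bounded}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $K>0$, let $Y^K$ be the solution with jumps $\zeta_i\wedge e^K$, and let $\gamma_K$ be its exponent from Proposition~\ref{prop:bounded}. These exponents increase with $K$, and we put $\gamma=\lim_K\gamma_K$. Since $Y\geq Y^K$,
\[
\liminf_{t\to\infty}t^{-1}\log Y_0(t)\geq\gamma\quad\text{a.s.}
\]
Lemma~\ref{lem:compare} and Proposition~\ref{prop:lower} give $\E[\log Y_0^K(t)]\geq(cJ(K)-C)t-CK$. Hence $\gamma\geq cJ-C$. This proves the theorem if $J=\infty$.

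Now let $J<\infty$. Apply Proposition~\ref{prop:upper} with $t=2^{n+1}$ and $U=\eps2^n$. By Lemma~\ref{lem:sum}, the error probabilities are summable. Since $S_{1/8}$ is nondecreasing and $\eps$ is arbitrary, $\limsup_tS_{1/8}(t)/t\leq CJ$. By Lemma~\ref{lem:compare},
\begin{equation}\label{eq:apriori}
\limsup_{t\to\infty}t^{-1}\log Y_0(t)\leq CJ+\widetilde m\quad\text{a.s.}
\end{equation}
This gives the upper bound in \eqref{eq:gamma}.

To prove convergence, fix $\eps\in(0,1)$. Let $\widehat Y$ be the solution in which each jump $\zeta_i=e^{u_i}>e^K$ is replaced by $e^{K+(u_i-K)/\eps}$, while the other jumps are unchanged. H\"older's inequality for the sum over chains gives
\[
Y_0(t)\leq Y^K_0(t)^{1-\eps}\,\widehat Y_0(t)^\eps.
\]
The tail of the new weights equals $\onu(u)$ for $u<K$ and is at most $\onu(\eps u)$ for $u\geq K$. Their integral \eqref{eq:J} is therefore at most $J+\eps^{-q}(J-J(\eps K))$. The constant $\widetilde m$ is the same for $\widehat Y$ as for $Y$. Applying \eqref{eq:apriori} to $\widehat Y$ and letting $K\to\infty$, we obtain
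\[
\limsup_{t\to\infty}t^{-1}\log Y_0(t)\leq(1-\eps)\gamma+\eps(CJ+\widetilde m)\quad\text{a.s.}
\]
It remains to let $\eps\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Since $t=o(f(t))$, Lemma~\ref{lem:compare} reduces the lower bounds to $S_{1/4}$ and the upper bound to $S_{1/8}$. Put $t_n=2^n$.

(1) Fix $M\geq1$. Consider the jumps with
\[
\tau_i\in(t_{n-1},t_n],\qquad u_i>2Mf(2t_n),\qquad|\eta_i|^2\leq u_it_n.
\]
Their numbers are independent for different $n$. Since $2Mf(2t_n)\leq f(4Mt_n)$, they are Poisson distributed with means at least $c\,t_n^{1+d/2}\Phi(f(4Mt_n))$. These means are not summable, because $\Phi\circ f$ is nonincreasing and $I(f)=\infty$. So such a jump exists for infinitely many $n$.

The straight path from $(2t_n,0)$ to such a jump has energy at most $u_i$. Hence $S_{1/4}(2t_n)\geq\frac34u_i\geq Mf(2t_n)$ infinitely often. As $M$ is arbitrary, (1) follows.

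(2) Fix $\eps\in(0,1)$. By Proposition~\ref{prop:upper} and Lemma~\ref{lem:sum}, almost surely, for all large $n$ and all $t\in[t_n,t_{n+1}]$,
\[
S_{1/8}(t)\leq S_{1/8}(t_{n+1})\leq C\big(\eps f(t_n)+t_nJ(f(t_n))\big).
\]
Dividing by $f(t)\geq f(t_n)$ and letting $\eps\downarrow0$ gives the upper bound.

The lower bound is trivial if $\kappa(f)=0$, since $Y\geq1$. Otherwise, let $0<\kappa<\kappa(f)$. From $I(f)<\infty$ and monotonicity we get $t^{1+d/2}\Phi(f(t))\to0$. Using $f(\eps t)\leq\eps f(t)$, we deduce that
\[
\frac t{f(t)}\big(J(f(t))-J(\eps f(t))\big)\leq C_\eps\Big(t^{1+d/2}\Phi(f(\eps t))\Big)^{\frac2{d+2}}\longrightarrow0.
\]
So there are arbitrarily large $t$ with $tJ(\eps f(t))\geq\kappa f(t)$. For such $t$ and small $\eps$, \eqref{eq:lowertail} with $U=\eps f(t)$ gives
\[
\p\big(S_{1/4}(t)\geq c\kappa f(t)\big)\geq1-e^{-c\kappa/\eps}.
\]
By Fatou's lemma, $\limsup_tS_{1/4}(t)/f(t)\geq c\kappa$ with at least this probability. Now let $\eps\downarrow0$ and $\kappa\uparrow\kappa(f)$.
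\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The criterion follows from Theorem~\ref{thm:main}. For $\beta\leq1+d/2$, the asserted order of growth is that of $f(t)=tJ(t)$. We have $\Phi(U)\asymp U^{-1-d/2}(\log U)^{-\beta}$, so
\[
t^{d/2}\Phi(f(t))=O\big(t^{-1}(\log t)^{-1-d/2}\big).
\]
Hence $I(f)<\infty$. Also $\kappa(f)<\infty$, and Theorem~\ref{thm:test} gives the upper bound.

For the lower bound, apply \eqref{eq:lowertail} at integer times $n$ with $U=\sqrt n$. The error probabilities are summable, and $J(\sqrt n)\asymp J(n)$. The claim follows from the monotonicity of $S_{1/4}$ and Lemma~\ref{lem:compare}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
The quantities $T_n$, $M_n$ and $N_n$ are monotone, subadditive and homogeneous of degree one in the weights. Also $\|sX\|=s\|X\|$ for $s>0$. We may assume that $X$ is not almost surely zero.

\emph{Upper bound.} We claim that
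\begin{equation}\label{eq:animal}
\E[N_n]\leq Cn\|X\|,\qquad\limsup_{n\to\infty}N_n/n\leq C\|X\|\quad\text{a.s.}
\end{equation}
Suppose that $\|X\|<\infty$, and rescale $X$ so that $J=\eps_0$. A walk around a spanning tree visits all sites of an animal of size $n$ in at most $2n$ steps. Interpolating and then stopping this walk gives a $1$-Lipschitz path with $\En(\phi)\leq2n$.

The weights at most $1$ contribute at most $n$. To the weights in $(1,n/A]$ we apply Proposition~\ref{prop:bulk} in setting (L), with $t=2n$ and $U=n/A$. This gives
\[
N_n\leq Cn+R+R',\qquad R'=\sum_{y\in[-n,n]^D\cap\Z^D}X_y\one_{\{X_y>n/A\}}.
\]
By Lemma~\ref{lem:levels}, $\E[X^D]\leq C$, so $\E[R']\leq Cn$. Moreover,
\[
\p(R'>0)\leq Cn^D\onu(n/A)\leq C\Psi(2n,n/A).
\]
Thus $\E[N_n]\leq Cn$. By Lemma~\ref{lem:sum}, almost surely $R=R'=0$ for all large powers $n$ of $2$. Since $N_n$ is nondecreasing, \eqref{eq:animal} follows.

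\emph{Lower bound.} We claim that, for all $U\geq0$ and $n\geq1$,
\begin{equation}\label{eq:directed}
\E[T_n]\geq cn\|X\wedge U\|-CU.
\end{equation}
The case $U=0$ is trivial. Otherwise, replace $X$ by $X\wedge U$, and rescale so that $J$ equals a small constant $\eps_1=\eps_1(d)$. It then suffices to prove $\E[T_n]\geq cn-CU$, where $U$ now denotes the rescaled bound.

Take a Poisson process on $\R^D\times(0,\infty)$ with intensity $\dd z\,\nu(\dd u)$. Let $X'_y$ be the largest weight in the cube $y+[0,1)^D$, or $0$ if the cube is empty. The $X'_y$ are i.i.d., and
\[
\p(X'_y>u)=1-e^{-\onu(u)}\leq\p(X>u).
\]
So it suffices to bound the last passage time for the weights $X'_y$.

Use the direction $(1,\dots,1)/\sqrt D$ as time and its orthogonal complement as space. Apply Proposition~\ref{prop:lower} with $t=n\sqrt D$ and $\sigma=1/(2\sqrt D)$. If $\eps_1$ is small, then part (2) applies and the time separation is at least $2\sqrt D$.

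List the origin, the chosen points and $(n,\dots,n)$ in order of time. From each chosen point to the next entry, and from the origin to the first chosen point, every coordinate increases by at least $(1/\sqrt D-\sigma)2\sqrt D=1$. So the chosen points lie in distinct cubes, and the corresponding sites lie on one directed path from $0$ to $(n,\dots,n)$. Therefore $\E[T_n]\geq\E[B]\geq cn-CU$, which proves \eqref{eq:directed}.

\emph{Proof of (1).} For bounded weights, the three ratios converge almost surely and in $L^1$ to constants. For $M_n$ and $N_n$ this is the theorem of Gandolfi and Kesten \cite{GK94}, and for $T_n$ it is the subadditive ergodic theorem.

Fix one of the three quantities, and let $g_K$ be its limit for the weights $X\wedge K$. By \eqref{eq:animal}, \eqref{eq:directed} and $T_n\leq M_{Dn+1}\leq N_{Dn+1}$,
\[
c\|X\wedge K\|\leq g_K\leq C\|X\wedge K\|.
\]
Hence $g_\infty=\lim_Kg_K$ lies in $[c\|X\|,C\|X\|]$. By monotonicity, the limit inferior for the weights $X$ is at least $g_\infty$. If $\|X\|<\infty$, subadditivity and \eqref{eq:animal} bound the limit superior by $g_K+C\|(X-K)_+\|$. This tends to $g_\infty$ as $K\to\infty$, by dominated convergence.

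\emph{Proof of (2).} For any $U\geq0$, write $X=(X\wedge U)+(X-U)_+$. Apply \eqref{eq:animal} to the first part, and sum the second part over all sites within distance $Dn$ of the origin. This gives $\E[N_{Dn+1}]\leq CK_n$.

Conversely, let $U=\inf\{u\geq0:\p(X>u)\leq n^{-D}\}$. Every site of $[0,n]^D$ lies on a directed path from $0$ to $(n,\dots,n)$. So $T_n$ is at least the largest weight in this box, and
\[
\E[T_n]\geq c\int_0^\infty\big(1\wedge n^D\p(X>u)\big)\,\dd u=c\big(U+n^D\E[(X-U)_+]\big).
\]
A suitable convex combination of this inequality and \eqref{eq:directed} gives $\E[T_n]\geq cK_n$.
\end{proof}

\end{document}
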